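\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemm}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Fact}[Thm]{Fact}
\newtheorem*{uThm}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\Cb}{\operatorname{Cb}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Zilber's trichotomy on Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zilber's trichotomy is proved for all strongly minimal structures on $\R^d$, $d\geq 2$, whose definable sets are $F_\sigma$. If such a structure is not locally modular, then $d=2$ and the structure is in finite correspondence with the pure complex field. No ambient tame structure, differentiability or Noetherianity is assumed. We also show that an expansion of the complex field by an infinite, coinfinite $F_\sigma$ subset of $\C$ never has finite Morley rank. Thus, while the theories of green points have natural models on the complex numbers, bad fields have none of the same kind.
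\end{abstract}

\maketitle

\section{Introduction}

In this paper, we ask whether the structures of finite Morley rank produced by Hrushovski's method can be realised on the spaces of classical mathematics. We show that a weak topological hypothesis already rules out the strongly minimal ones, because it forces the conjecture of Zilber that they were built to refute.

The question comes from the theories of green points. These were constructed by Poizat \cite{Po1} and, in greater generality, by Caycedo \cite{Cay}. They describe an algebraically closed field of Morley rank $\omega\cdot2$ with a multiplicative subgroup of rank $\omega$. Following \cite{Z1}, Caycedo and Zilber \cite{CZ} found models on the complex numbers, in which the green subgroup is
\[
G=\exp((1+\beta i)\R+Q),
\]
with $Q$ a non-trivial divisible subgroup of $\R$ of finite rank. Their result is unconditional when $\beta$ is generic in $\R_{\exp}$. It belongs to Zilber's programme \cite{Z2} of finding analytic prototypes for Hrushovski's constructions. The second step of those constructions, the \emph{collapse}, produces structures of finite rank: new strongly minimal sets \cite{Hr1}, fusions \cite{Hr2} and bad fields \cite{BHMW}. We prove that, in the following two senses, the programme does not extend to this step.

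\begin{uThm}[Theorem \ref{main}]
Let $\M$ be a strongly minimal structure on $\R^d$, $d\geq2$, all of whose definable sets are $F_\sigma$. If $\M$ is not locally modular, then $d=2$ and $\M$ is in definable finite-to-finite correspondence with an interpretable field $K\cong\C$. The structure induced on $K$ is that of a pure field.
\end{uThm}

\begin{uThm}[Theorem \ref{coloured}]
In an expansion of the complex field of finite Morley rank, every definable $F_\sigma$ subset of $\C$ is finite or cofinite.
\end{uThm}

The group $G$ above is $F_\sigma$, so ``finite Morley rank'' cannot be weakened to ``$\omega$-stable'' in the second theorem.

Let us compare these statements with earlier work. Hrushovski and Zilber \cite{HZ} proved the trichotomy for Zariski geometries, where the definable sets come from Noetherian topologies obeying a dimension theorem. A second line of work treats structures interpreted in a tame ambient structure. Castle \cite{Ca1} settled the case of algebraically closed fields of characteristic zero. Castle, Hasson and Ye \cite{CHY} settled all characteristics, by axiomatising the ambient structure. For o-minimal fields, dimension one is excluded in \cite{HOP} and dimensions above two in \cite{Ca2}, while two-dimensional groups are treated in \cite{EHP}. Purity of strongly minimal expansions of $\C$ is due to Marker \cite{Ma} in the semialgebraic case and to Peterzil and Starchenko \cite{PS} in the o-minimal case.

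In our setting there is no ambient structure to supply a dimension theory, a frontier inequality or derivatives. The hypothesis holds for structures on $\R^d$ definable in an o-minimal expansion of the real field, so over the reals the first theorem covers every dimension $d\geq2$ of that problem. But it also holds, for instance, for every model complete structure with closed relations and continuous operations, however irregular these may be.

The proof has two parts. The first bounds the closure of a definable set by a definable set of the same rank. The idea of detecting closure points by counting intersections goes back to \cite{PS}, and our statement is modelled on the \emph{detection of closures} of \cite{Ca1,CHY}. We replace the geometry used there by Baire category and the Brouwer degree. The second part obtains a group, and then a field, by letting points of a curve collide, as in \cite{HZ}. Having no slopes to work with, we take Hausdorff limits of correspondences on a pencil of curves. Borsuk's theorem shows that these limits cannot degenerate.

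The last point needs $d\geq2$, and we leave the case $d=1$ open. We also do not know whether ``$F_\sigma$'' can be replaced by ``Borel''.

Here is the plan. Section~\ref{sec:str} sets up the structures and their generic continuity. Closures are studied in Section~\ref{sec:cl}, and the field is interpreted in Section~\ref{sec:lim} and identified in Section~\ref{sec:fields}. Section~\ref{sec:col} deals with expansions of $\C$ of arbitrary finite rank.

\section{Structures}\label{sec:str}

In this section we introduce the structures to be studied, and the tools from stability theory and topology that will be applied to them. For the former we refer to \cite{Pi1}.

\subsection{Preliminaries}

\begin{Def}
A \emph{Euclidean structure} is a strongly minimal structure $\M$ with universe $M=\R^d$ in which every definable subset of every $M^n$ is $F_\sigma$, or equivalently $\sigma$-compact. Definable sets may have parameters.
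\end{Def}

\begin{Rem}
Taking $\R^d$ as the universe loses little. Suppose a space is a disjoint union of countably many open cells, of largest dimension $d\geq1$; smooth manifolds and infinite o-minimal sets are examples. After subdividing, it has $\aleph_0$ cells of each dimension $0,\dots,d$, and so does $\R^d$. Matching the cells gives a bijection with $\R^d$ that preserves $\sigma$-compactness in all cartesian powers.
\end{Rem}

Until the end of Section~\ref{sec:lim}, $\M$ is a Euclidean structure that is not locally modular, and $d\geq2$. Passing to a reduct, we assume the language is countable, so that $\M$ is saturated. We name the elements of a countable elementary submodel of infinite dimension. Every imaginary is then definable over a real tuple with which it is interalgebraic.

Parameter sets are countable, and $\rk$ is Morley rank. A \emph{curve} is a definable subset of $M^2$ of rank at most $1$. For a tuple $a$ and a set of indices $I$, we write $a_I$ for the corresponding subtuple.

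We need two theorems of Hrushovski. The first says that pseudolinear strongly minimal sets are locally modular \cite[Chapter 5, \S3]{Pi1}.

\begin{Fact}\label{ample}
For every $m$ there is a strongly minimal curve whose canonical base has rank $m$.
\end{Fact}

Each new generic point of such a curve lowers the rank of the canonical base by one, until it becomes algebraic. Hence $l$ independent generic points have total rank $l+\min(l,m)$.

The second is the group configuration theorem, together with the classification of groups acting on strongly minimal sets (\cite{Bo}, \cite[Chapter 5, \S4]{Pi1}, \cite[Chapter 3]{Po2}).

\begin{Fact}\label{config}
Let $k\in\{1,2\}$. Let $c_1,c_2,c_3$ be imaginaries of rank $k$ over $A$, pairwise independent, each algebraic over $A$ and the other two. Let $s_1,s_2,s_3\in M\setminus\acl(Ac_1c_2c_3)$. Suppose that, whenever $\{i,j,l\}=\{1,2,3\}$, the elements $s_j,s_l$ are interalgebraic over $Ac_i$, and $c_i$ is interalgebraic over $A$ with $\Cb(s_js_l/\acl(Ac_i))$. Then $\M$ interprets a strongly minimal abelian group if $k=1$, and a strongly minimal algebraically closed field if $k=2$.
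\end{Fact}

We fix two consequences of Fact~\ref{ample}.

\smallskip
\noindent\textbf{A family of curves.}
Take $m=2$, replace the canonical base by a real tuple, and use compactness. This gives a $0$-definable set $P$ of rank $2$, a $0$-definable equivalence relation $\sim$ on $P$ with finite classes, and a $0$-definable family of infinite curves $(T_w)_{w\in P}$, such that:
\begin{itemize}
\item the projection of $P$ to its first two coordinates is finite-to-one;
\item the projection of each $T_w$ to its first coordinate is finite-to-one;
\item $T_w=T_{w'}$ if $w\sim w'$, and $T_w\cap T_{w'}$ is finite otherwise.
\end{itemize}
We say that $w=(y,z,\dots)$ \emph{lies over} $(y,z)$. If $\M$ expands the complex field, we take for $T_{(y,z)}$ the line $\{(\tau,y\tau+z):\tau\in\C\}$, and equality for $\sim$.

\smallskip
\noindent\textbf{Sets in general position.}
For $2\leq m\leq n$ there is a $0$-definable $Z_{n,m}\subset M^n$, of rank $m$ and degree $1$, whose generic points $z$ satisfy
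\begin{equation}\label{uniform}
\rk(z_I)=\min(|I|,m)\quad\text{for all }I.
\end{equation}
Indeed, take $n$ independent generic points $(x_i,z_i)$ of a curve as in Fact~\ref{ample}. Then \eqref{uniform} holds over the $x_i$, and we may move the $x_i$ into the named model.

\subsection{Regular tuples}

\begin{Def}
An independent tuple $b\in M^r$ over $A$ is \emph{regular over $A$} if the following holds for every $A$-definable $X\subset M^r\times M^l$ with finite fibre $X_b$. Over some open neighbourhood of $b$, the set $X$ is a finite, possibly empty, union of pairwise disjoint graphs of continuous maps.
\end{Def}

\begin{Lemm}\label{baire}
The tuples regular over $A$ form a comeagre subset of $M^r$.
\end{Lemm}
\begin{proof}
Every non-empty open set contains tuples independent over any given parameter set. So a non-generic definable set has empty interior and, being $F_\sigma$, is meagre.

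Fix $X$ whose generic fibre has a finite size $N$. The set of $b$ with $|X_b|=N$ is comeagre and $F_\sigma$, so every non-empty open set contains a ball $V$ inside it. The set of tuples $(b,c_1,\dots,c_N)$ with distinct $c_i\in X_b$ is $\sigma$-compact. It is therefore a countable union of compact sets on each of which $c_1,\dots,c_N$ range over pairwise disjoint sets. By Baire's theorem, one of these projects onto a set containing a ball $V'\subset V$. Over $V'$ this projection is injective, so it has a continuous inverse. Thus the condition for $X$ holds on a dense open set. There are only countably many $X$.
\end{proof}

Let $b$ be regular over $A$ and let $c\in\acl(Ab)$ be a real tuple. Choose an $A$-definable $X$ with $X_b$ finite and $c\in X_b$. The graph through $(b,c)$ defines a germ $c(\cdot)$ at $b$. If an imaginary has the form $F(c)$ with $F$ definable, its germ is $F(c(\cdot))$.

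\begin{Lemm}\label{germs}
\begin{enumerate}
\item Near $(b,c)$, every $X$ as above coincides with the graph of the same germ $c(\cdot)$. Every $A$-definable relation satisfied by $(b,c)$ is satisfied by $(b',c(b'))$ for all $b'$ near $b$.
\item If $c$ is an imaginary interalgebraic with $b$ over $A$, its germ is injective near $b$. If moreover $c\in M^r$, the germ is a local homeomorphism and $c$ is regular over $A$.
\item Subtuples of $b$ are regular over $A$.
\end{enumerate}
\end{Lemm}
\begin{proof}
(1) If $X'\subset X$ contains $(b,c)$, its graph through $(b,c)$ is a continuous section of $X$. It therefore agrees with that of $X$ near $b$. Apply this to intersections.

(2) Choose an $A$-definable finite-to-finite relation $X$ such that $X_b$ is the set of conjugates of $c$ over $Ab$. The set of pairs $(b',b'')$ with $X_{b'}\cap X_{b''}\neq\emptyset$ has finite fibres and contains the diagonal near $b$. By (1) it equals the diagonal near $(b,b)$. So the germ is injective. For $c\in M^r$ it is also open, by invariance of domain.

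Now let $X'$ be $A$-definable with finite fibre at $c$. Then
\[
\{(b',c',e):(b',c')\in X,\ (c',e)\in X'\}
\]
has finite fibre at $b$, so it is a union of graphs near $b$. Those on which $c'=c(b')$ give the required graphs for $X'$.

(3) is immediate.
\end{proof}

We call an arbitrary real tuple \emph{regular over $A$} if it is interalgebraic over $A$ with a regular independent tuple. By the lemma, every tuple algebraic over a regular tuple is regular, every basis of a regular tuple is regular, and changes of basis are local homeomorphisms. A tuple regular over $A'\supset A$ is regular over $A$ if it has the same rank over both. Since all independent $r$-tuples have the same type, every type has a regular realisation, with a chosen basis in any prescribed non-empty open set.

\subsection{Degrees}

We use the standard properties of the Brouwer degree, including Borsuk's theorem that odd maps have odd degree \cite[Chapter 1]{De}.

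\begin{Lemm}\label{swap}
Let $\Theta$ be a continuous map from a neighbourhood of $(\xi,\tau)$ in $\R^N\times\R^N$ to $\R^N$. Suppose its zero set is the graph of a local homeomorphism taking $\tau$ to $\xi$. Then the local degrees of $\Theta(\cdot,\tau)$ at $\xi$ and of $\Theta(\xi,\cdot)$ at $\tau$ agree up to sign.
\end{Lemm}
\begin{proof}
After a change of coordinates, $\xi=\tau=0$ and the zero set is the diagonal. The homotopy $\Theta((1-\lambda)v,-\lambda v)$, $0\leq\lambda\leq1$, vanishes only for $v=0$.
\end{proof}

For a closed ball $D$, let $\frac12D$ be the concentric ball of half the radius. The next lemma is taken from the usual proof of invariance of domain.

\begin{Lemm}\label{borsuk}
Let $D\subset\R^d$ be a closed ball of radius $r$, and let $\psi:D\to\R^d$ be continuous with fibres of diameter less than $r/2$. Every connected set that meets $\psi(\frac12D)$ and misses $\psi(\partial D)$ is contained in $\psi(D)$.
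\end{Lemm}
\begin{proof}
Take the centre to be $0$. On $\partial D$, the homotopy
\[
\psi\Big(\frac{v}{1+\lambda}\Big)-\psi\Big(\frac{-\lambda v}{1+\lambda}\Big),\qquad 0\leq\lambda\leq1,
\]
has no zero and joins $\psi-\psi(0)$ to an odd map. So $\psi$ has odd degree at $\psi(0)$. The connected set $\psi(\frac12D)$ misses $\psi(\partial D)$, and the degree is constant on the components of $\R^d\setminus\psi(\partial D)$.
\end{proof}

\section{Closures}\label{sec:cl}

Our next task is to bound the Euclidean closure $\overline Y$ of a definable set $Y$. The bound has to be a single definable set, valid at all points of an open set, since we shall have no control over the position of the limit points in Section~\ref{sec:lim}.

\subsection{The closure theorem}

\begin{Def}
Two tuples $y,y'\in M^n$ are \emph{twins} if $y_i$ and $y'_i$ are interalgebraic over $\emptyset$ for every $i$.
\end{Def}

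\begin{Thm}\label{closure}
For every $N$ there is a dense open $U\subset M$ with the following property. Let $n\leq N$, let $A$ be algebraically closed, and let $Y\subset M^n$ be $A$-definable of rank $r$. Then there is an $A$-definable set $Y^\sharp\supset\overline Y\cap U^n$ such that every $y\in Y^\sharp$ with $\rk(y/A)\geq r$ is a twin of a point of $Y$. In particular $\rk Y^\sharp\leq r$.

If $\M$ expands the complex field, we may take $U=\C$, and every such $y$ belongs to $Y$.
\end{Thm}

\begin{proof}
\textbf{The set $U$.}
A \emph{box} is a product of three open subsets of $M$, together with continuous maps on it
\[
w(y,z)\in P,\qquad t(y,z,\tau)=(\tau,\eta(y,z,\tau))\in T_{w(y,z)},
\]
where $w(y,z)$ lies over $(y,z)$. Every regular independent triple lies in a box, by Lemma~\ref{germs}. So the boxes cover a dense open subset of $M^3$. By the Kuratowski--Ulam theorem, for all $z$ in a comeagre set, the open set
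\[
U_z=\{y:(y,z,\tau)\text{ lies in a box for some }\tau\}
\]
is dense.

For $2\leq m\leq n\leq2N$, choose a regular generic point $z^0$ of $Z_{n,m}$ with all its coordinates in this comeagre set. This is possible because each coordinate is locally an open function of a basis. Let $U$ be the intersection of the finitely many resulting sets $U_{z^0_i}$. For the family of lines in $\C^2$, the whole of $\C^3$ is a box, and $U=\C$.

\smallskip
\noindent\textbf{Reductions.}
We use induction on $r$. The cases $r=0$ and $n=1$ are trivial. We may treat the pieces of a finite partition of $Y$ separately, and we may delete a coordinate that is constant on $Y$. So assume that $Y$ has degree $1$, that no coordinate of its generic point is algebraic over $A$, and that $n\geq2$.

Now repeat every coordinate, and write $n$ for the new, doubled, length. All tuples $y$ below are doubled in this way. Put $m=n-r\geq2$ and $Z=Z_{n,m}$.

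Let $y\in Y$ be generic and $\emptyset\neq I\subsetneq\{1,\dots,n\}$. Then $\rk(y_I/A)\geq1$. Also $\rk(y_I/A)\geq r-(n-|I|)+1$, since deleting one coordinate loses no rank. With \eqref{uniform} this gives
\begin{equation}\label{rotund}
\rk(y_I/A)+\min(|I|,m)>|I|.
\end{equation}

\smallskip
\noindent\textbf{The count.}
We extend the terms ``lies over'' and $\sim$ coordinatewise to $P^n$, and put $T_w=\prod_iT_{w_i}\subset M^{2n}$. Let $W$ be the set of $w\in P^n$ lying over a point of $Y\times Z$, so that $\rk W\leq n$. Let $W_t=\{w\in W:t\in T_w\}$.

If $t$ is generic in $M^{2n}$ over $A$, then every $w\in W_t$ has rank $n$ over $A$ and is algebraic over $At$. Such a $w$ lies over independent generic points of $Y$ and $Z$, so $\rk(w_I/A)>|I|$ by \eqref{rotund}. By compactness there are an integer $\mu\geq0$ and a generic $A$-definable $T^\circ\subset M^{2n}$ such that, for all $t\in T^\circ$, the set $W_t$ is finite and meets exactly $\mu$ classes of $\sim$, and
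\begin{equation}\label{fibre}
\rk(w/Aw_I)<n-|I|\qquad\text{for } w\in W_t,\ \emptyset\neq I\subsetneq\{1,\dots,n\}.
\end{equation}

Suppose $w,w'\in P^n$ and $t\in T_w\cap T_{w'}$, and let $I=\{i:w_i\sim w'_i\}$. For $i\notin I$ we have $t_i\in\acl(w_iw_i')$. Hence
\begin{equation}\label{two}
\rk(w't/Aw)\leq\rk(w'/Aw)+|I|\leq\rk(w'/Aw'_I)+|I|.
\end{equation}

A \emph{flag over $y$} is a pair $(w,t)$ such that $w\in P^n$ lies over $(y,z)$ for some $z\in Z$, $t\in T_w$, and $\rk(wt/Ay)=m+n$. Let $Y_1$ be the set of $y$ over which some flag has $t\notin T^\circ$. Let $Y_2$ be the set of $y$ over which some flag has $w$ equivalent to a point of $W$. Both sets are $A$-definable, by definability of rank.

\smallskip
\noindent\textbf{Claim 1:} $\rk Y_1<r$.

Let $(w,t)$ be a flag over $y$, where $\rk(y/A)=r+e$ with $e\geq0$. Then $\rk(w/A)=n+e$. Moreover $\rk(w_I/A)\geq|I|$ for all $I$, by \eqref{uniform} and the inequality $\rk(y_I/A)\geq r-(n-|I|)$.

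Let $w'$ be a conjugate of $w$ over $At$, independent from $w$ over $At$. The left side of \eqref{two} is $n+\rk(w/At)$, and the right side is at most $n+e$. So $\rk(w/At)\leq e$. Since $\rk(wt/A)=2n+e$, the point $t$ is generic, and $t\in T^\circ$.

\smallskip
\noindent\textbf{Claim 2:} every $y\in Y_2$ with $\rk(y/A)\geq r$ is a twin of a point of $Y$.

Take a flag over $y$ with $w\sim w'\in W$, where $w$ lies over $(y,z)$ and $w'$ over $(y',z')$. As $\rk(w'/A)\geq n$, the point $y'$ is generic in $Y$. If $j$ is the index that repeats $i$, then
\[
y'_i\in\acl(y_iz_i)\cap\acl(y_iz_j)=\acl(y_i),
\]
because $z_i,z_j$ are independent over $y$. Since $y'_i$ is not algebraic, exchange proves the claim. For the family of lines, $w=w'$ and so $y\in Y$.

\smallskip
By Claim 1, the induction hypothesis applies to $Y\cap Y_1$. Put
\[
Y^\sharp=Y_1\cup Y_2\cup(Y\cap Y_1)^\sharp .
\]
It remains to show that $Y^\sharp\supset\overline Y\cap U^n$. Suppose $y\in(\overline Y\cap U^n)\setminus Y^\sharp$. Then $y$ is the limit of a sequence $y^j\in Y\setminus Y_1$.

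For each $i$ choose a box containing a point $(y_i,z_i^0,\tau_i^0)$. Then choose $z\in Z$ near $z^0$ and $\tau$ near $\tau^0$ so that $(z,\tau)$ is regular, of rank $m+n$, over $A$, $y$ and all the $y^j$. The boxes give a flag $(w,t)$ over $y$ and, for large $j$, flags $(w^j,t^j)$ over $y^j$ converging to it. We have $t,t^j\in T^\circ$ and $w^j\in W_{t^j}$, while $w$ is not equivalent to any point of $W$.

\smallskip
\noindent\textbf{Claim 3:} every $w'\in W_t$ is a limit of points of $W_{t^j}$, and each $w'_i$ is regular of rank $2$.

The set $I=\{i:w_i\sim w'_i\}$ is proper. As $\rk(t/Aw)=n$, \eqref{fibre} and \eqref{two} force $I=\emptyset$ and $\rk(w'/Aw)=n$. So $w'$ is generic in $W$ over $Aw$, each $w'_i$ has rank $2$ over $Aw$, and $t_i\in\acl(w_iw'_i)$. Since $w'\in\acl(At)$, the whole tuple $(w,t,w')$ is regular over $Ay$.

We next check that $z_i\in\acl(Ayt_i)$. Otherwise $\rk(t_i/Ay)=1$. An independent conjugate $w_i^*$ of $w_i$ over $Ayt_i$ then gives $\rk(w_iw^*_it_i/Ay)=3$. But $w_i^*\not\sim w_i$, so $t_i\in\acl(w_iw_i^*)$ and this rank is at most $2$.

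Writing $t_i=(\tau_i,\eta_i)$, we conclude:
\begin{itemize}
\item[(a)] $(z_i,\tau_i)$ and $(\eta_i,\tau_i)$ are interalgebraic over $Ay$;
\item[(b)] $z_i$ and $\tau_i$ are interalgebraic, and not algebraic, over $Ayw'_i$.
\end{itemize}
By (b), $(w'_i,t_i)$ is regular of rank $3$ over $Ay$, hence over $\emptyset$. So there is a continuous $\phi_i$ such that, for $w^*\in P$ near $w'_i$ and $(\tau^*,\eta^*)$ near $t_i$,
\[
(\tau^*,\eta^*)\in T_{w^*}\iff\eta^*=\phi_i(w^*,\tau^*).
\]

Using the function $\eta$ of the $i$th box, put
\[
\theta_i(z^*,\tau^*)=\eta(y_i,z^*,\tau^*)-\phi_i(w'_i,\tau^*).
\]
By (b) and Lemma~\ref{germs}, the zero set of $\theta_i$ near $(z_i,\tau_i)$ is the graph of a local homeomorphism. By (a), $\theta_i(\cdot,\tau_i)$ is locally injective, so it has local degree $\pm1$. By Lemma~\ref{swap}, so does $\theta_i(z_i,\cdot)$.

Let $\xi\in M^n$ be a basis of $w'$ over $A$, and let $w'(\xi^*)\in W$ be the corresponding germ. For $t^*=(\tau^*_i,\eta^*_i)_i$ near $t$, put
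\[
\Theta(\xi^*,t^*)=\big(\eta^*_i-\phi_i(w'_i(\xi^*),\tau^*_i)\big)_{i\leq n}\in\R^{dn}.
\]
This vanishes exactly when $w'(\xi^*)\in W_{t^*}$.

Restrict $t^*$ to the points $(t(y_i,z_i,\tau_i^*))_i$, with $y$ and $z$ fixed. The tuples $(z_1,\dots,z_m,\tau)$ and $(z_1,\dots,z_m,\xi)$ are both bases of $(w,t,w')$ over $Ay$. So, by Lemma~\ref{germs}, the zero set of the restriction is the graph of a local homeomorphism between $\tau^*$ and $\xi^*$. For $\xi^*=\xi$, the restriction is the product of the maps $\theta_i(z_i,\cdot)$, and has degree $\pm1$. By Lemma~\ref{swap}, $\Theta(\cdot,t)$ has an isolated zero of degree $\pm1$ at $\xi$. Hence $\Theta(\cdot,t^j)$ has zeros converging to $\xi$. This proves the claim.

\smallskip
Choose $\mu$ pairwise inequivalent points of $W_t$, and approximate them by points of $W_{t^j}$. By regularity, $\sim$ is a finite union of continuous graphs over a neighbourhood of each $w'_i$. So inequivalence to $w'$ persists under small perturbations of both points. For large $j$, the $\mu$ approximations and $w^j$ are therefore pairwise inequivalent points of $W_{t^j}$. This contradicts $t^j\in T^\circ$.
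\end{proof}

\subsection{Two consequences}

From now on, $U$ is the set given by Theorem~\ref{closure} for $N=8$.

\begin{Cor}\label{drop}
Let $n<8$ and let $Y\subset M\times M^n$ be $A$-definable, with all fibres over $M$ of rank at most $l$. For $x\in U$, the set $\{y\in U^n:(x,y)\in\overline Y\}$ is contained in an $\acl(Ax)$-definable set of rank at most $l$.
\end{Cor}
\begin{proof}
Assume $x\in A=\acl(A)$. We have $\rk Y\leq l+1$. A point $(x,y)\in Y^\sharp$ of rank greater than $l$ would be a twin of a point of $Y$ with first coordinate in $A$. But such points have rank at most $l$.
\end{proof}

\begin{Cor}\label{code}
Let $D\subset U$ be a closed ball and let $g:D\to U$ be a continuous map whose graph is contained in a curve. There is an imaginary $c=c(g)$ such that, for all $a\in D$ and all $A$:
\begin{enumerate}
\item $\rk(a,g(a)/c)\leq1$;
\item if $a\notin\acl(Ac)$, then $\Cb(a,g(a)/\acl(Ac))$ is interalgebraic with $c$.
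\end{enumerate}
\end{Cor}
\begin{proof}
Cover the curve by a finite set and finitely many strongly minimal curves $C_i$, each definable over its canonical base $c_i$. By Theorem~\ref{closure}, a point $p\in\overline{C_i}\cap U^2$ has rank at most $1$ over $c_i$. If $p$ is not algebraic over $Ac_i$, it is a twin of a generic point of $C_i$ over $Ac_i$. In that case $\Cb(p/\acl(Ac_i))$ is interalgebraic with $c_i$.

Let $A_1$ be the algebraic closure of the finite set and all the $c_i$. For $a\in D\setminus A_1$, the $c_i$ with $(a,g(a))\in\overline{C_i}$ are therefore all interalgebraic. As $A_1$ is countable and $d\geq2$, the set $D\setminus A_1$ is connected and dense in $D$. So the graph of $g$ is covered by the sets $\overline{C_i}$ belonging to a single interalgebraicity class. Let $c$ be any member of this class.
\end{proof}

\section{Limits}\label{sec:lim}

We now produce the configurations of Fact~\ref{config}. The argument is run twice: first with $k=1$, to find a group, and then with $k=2$, using that group, to find a field.

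\subsection{Pencils}

Fix an algebraically closed set $A$. If $k=2$, assume that a strongly minimal abelian group $(G,+)$ is interpretable over $A$.

Let $w\in P$ be generic and let $(x,y)$ be generic in $T_w$. Then $(x,y)$ is generic in $M^2$, and some coordinate $s$ of $w$ completes it to a basis. Take a further independent $v\in M$. We choose these so that $(x,y,s,v)$ is regular over $A$ and $x,s\in U$.

For $a$ near $s$, the germ $w(x,y,a)$ gives a curve through $(x,y)$. Near $(x,y)$, this curve is the graph of a function $f_a$. The value $f_a(x')$ is continuous in $(a,x')$, and $f_a(x)=y$.

If $k=1$, put $q(y',v')=y'$. If $k=2$, choose elements of $G$ interalgebraic with $y$ and with $v$, and an element of $M$ interalgebraic with their sum. Lemma~\ref{germs} gives $G$-valued germs $\alpha,\beta,\gamma$ and a continuous $M$-valued germ $q$ such that, near $(y,v)$,
\begin{equation}\label{sum}
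\alpha(y')+\beta(v')=\gamma(q(y',v')).
\end{equation}
Here each of $y',v',q$ is locally a continuous function of the other two. The graph of $\alpha$ lies in an $A$-definable finite-to-finite correspondence between $M$ and $G$.

In both cases, for $u=(x',v')$ near $(x,v)$, put
\[
\psi_u(a)=q(f_a(x'),v').
\]
Note that $\psi_u$ is constant when $x'=x$. A sequence $u_j=(x_j,v_j)\to(x,v)$ is \emph{admissible} if all $x_j\neq x$. We now replace $A$ by $\acl(Axyv)$.

The curves through $(x,y)$ form a family of rank $1$. A point lying on infinitely many of them lies on two members generic and independent over it, so it is algebraic over $(x,y)$. There are thus only finitely many such points. After discarding finitely many values of $a$ and of $x'$, we obtain an $A$-definable $\Xi\subset M^3$ such that:
\begin{itemize}
\item $(a,x',f_a(x'))\in\Xi$ for all $a$ near $s$ and all $x'\neq x$ near $x$;
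\item for every $x'$, the relation $(a,x',y')\in\Xi$ between $a$ and $y'$ is finite-to-finite.
\end{itemize}

\begin{Lemm}\label{sep}
There is a closed ball $B\subset U$ near $s$ such that, for every admissible sequence, the largest diameter of a fibre of $\psi_{u_j}|_B$ tends to $0$.
\end{Lemm}
\begin{proof}
Apply Corollary~\ref{drop} to the set of $(x',a,a')$ such that $(a,x',y')$ and $(a',x',y')$ lie in $\Xi$ for some $y'$. It shows that, near $(s,s)$, all limits of pairs with $\psi_{u_j}(a_j)=\psi_{u_j}(a'_j)$ lie in one $A$-definable curve. Add the diagonal to this curve. If $s_0$ is regular over $A$, the curve coincides with the diagonal near $(s_0,s_0)$. Take for $B$ a small ball around such an $s_0$, and use compactness.
\end{proof}

Let $4\rho$ be the radius of $B$, and put $B'=\frac12B$.

\subsection{Limit maps}

Given admissible sequences $(u'_j)$ and $(u_j)$, put
\[
\Gamma_j=\{(a,b)\in B^2:\psi_{u'_j}(a)=\psi_{u_j}(b)\}.
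\]
If $(a,b)\in\Gamma_j$, we call $b$ a \emph{partner} of $a$. We pass freely to subsequences, and so assume that the compact sets $\Gamma_j$ converge in the Hausdorff metric to a set $\Gamma$, the \emph{limit relation}.

\begin{Lemm}\label{upper}
Every limit relation $\Gamma$ is contained in a curve. If $\Gamma$ contains the graph of a continuous map $g$ on a closed ball, then $\rk(c(g)/A)\leq k$.
\end{Lemm}
\begin{proof}
Let $Y$ be the set of tuples $(x',x'',a_0,b_0,\dots,a_k,b_k)$ for which there are $y'_i,y''_i$ with $(a_i,x',y'_i)\in\Xi$ and $(b_i,x'',y''_i)\in\Xi$, subject to the following condition.
\begin{itemize}
\item If $k=1$, then $y'_i=y''_i$ for all $i$.
\item If $k=2$, there are elements of $G$ corresponding to $y'_i$ and $y''_i$ whose difference does not depend on $i$.
\end{itemize}
Given $x'$, such a tuple is algebraic over $x''$, the $a_i$ and, if $k=2$, the common difference. So the fibres of $Y$ over $x'$ have rank at most $2k+1$.

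Any $k+1$ points of $\Gamma_j$ give a point of $Y$; for $k=2$ this follows from \eqref{sum}. By Corollary~\ref{drop}, $\Gamma^{k+1}$ is contained in a non-generic $A$-definable set $\Delta\subset(M^2)^{k+1}$.

The tuples in $(M^2)^k$ over which $\Delta$ has a generic fibre form a non-generic set $\Delta'$. If some tuple of $\Gamma^k$ is outside $\Delta'$, its fibre is a curve containing $\Gamma$. Otherwise $\Gamma^k\subset\Delta'$, and we repeat the argument with $\Delta'$. This proves the first statement.

For the second, take $a_0,\dots,a_k$ in the ball, independent over $Ac(g)$. If $\rk(c(g)/A)>k$, then by Corollary~\ref{code} each point $(a_i,g(a_i))$ has rank $2$ over $A$ and the preceding ones. This is impossible in $\Delta$.
\end{proof}

Say that $(u'_j)$ is \emph{close} to $(u_j)$ if, for all large $j$, every $a\in B'$ has a partner within distance $\rho$. The next lemma is the point where degeneration is excluded.

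\begin{Lemm}\label{maps}
If $(u'_j)$ is close to $(u_j)$, then $\Gamma\cap(B'\times B)$ is the graph of a continuous finite-to-one map $g:B'\to B$ with $|g(a)-a|\leq\rho$.
\end{Lemm}
\begin{proof}
We begin with a general observation.

\smallskip
$(*)$ \emph{Let $(a,b),(a',b')\in\Gamma$. Let $D\subset B$ be a closed ball centred at $a$, and let $L$ be a compact connected neighbourhood in $B$ of both $b$ and $b'$. If $\Gamma$ misses $\partial D\times L$, then $a'\in D$.}

\smallskip
Indeed, for large $j$ the connected set $\psi_{u_j}(L)$ meets $\psi_{u'_j}(\frac12D)$ and misses $\psi_{u'_j}(\partial D)$. By Lemmas~\ref{borsuk} and~\ref{sep}, it lies in $\psi_{u'_j}(D)$. Approximating $(a',b')$ by points of $\Gamma_j$ and using Lemma~\ref{sep} again gives $a'\in D$. The same statement holds with the two coordinates exchanged.

Suppose now that $\Gamma$ has an infinite fibre over an interior point $a$ of $B$. Take a curve containing $\Gamma$, and remove its finitely many infinite vertical fibres to get a curve $C$. By Corollary~\ref{drop}, the set
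\[
\Phi=\{b\in B:(a,b)\in\overline C\}
\]
is finite. Choose $(a,b)\in\Gamma$ with $b\notin\Phi$, and let $(a',b')\in\Gamma$ with $b'\notin\Phi$. Since $d\geq2$, the points $b$ and $b'$ have a common compact connected neighbourhood $L$ in $B$ that misses $\Phi$. Every small enough ball $D$ around $a$ satisfies the hypothesis of $(*)$. So $a'=a$, and we have shown
\begin{equation}\label{cross1}
\Gamma\subset(\{a\}\times B)\cup(B\times\Phi).
\end{equation}
Symmetrically, an infinite fibre over an interior point $b$ of the second factor gives a finite $\Phi'$ with
\begin{equation}\label{cross2}
\Gamma\subset(B\times\{b\})\cup(\Phi'\times B).
\end{equation}

By closeness, every $a\in B'$ has some $b$ with $(a,b)\in\Gamma$ and $|a-b|\leq\rho$; this $b$ is interior to $B$. Since $B'$ has radius $2\rho$, \eqref{cross2} is impossible. If \eqref{cross1} held, infinitely many points of $B'$ would share the same interior $b$, which gives \eqref{cross2}. So all fibres of $\Gamma$ over interior points are finite, in both directions.

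Finally, let $a\in B'$ and take $b$ as above. The boundary of any small ball $D$ around $b$ misses the finite fibre of $\Gamma$ over $a$. So $\Gamma$ misses $L\times\partial D$ for a small ball $L$ around $a$. By $(*)$ with the coordinates exchanged, the whole fibre lies in $D$. Hence the fibre is $\{b\}$. The resulting map has a compact graph, so it is continuous.
\end{proof}

We call $g$ the \emph{limit map} of the two sequences.

\begin{Prop}\label{lower}
Let $(u_j)$ be admissible and let $A'\supset A$ be countable. After passing to a subsequence, there is an admissible sequence close to $(u_j)$ whose limit map $g$ satisfies $\rk(c(g)/A')=k$.
\end{Prop}
\begin{proof}
Choose $a_0\in B'\setminus\acl(A')$. For $0\leq\lambda\leq1$ put
\[
u_j(\lambda)=\big(x+(1-\lambda)(x_j-x),\ v_j(\lambda)\big).
\]
If $k=1$, take $v_j(\lambda)=v_j$. If $k=2$, take the continuous path starting at $v_j$ along which $\psi_{u_j(\lambda)}(a_0)$ is constant. In both cases $u_j(\lambda)\to(x,v)$ uniformly in $\lambda$. Call $b\in B$ a \emph{partner of $a$ at time $\lambda$} if $\psi_{u_j(\lambda)}(a)=\psi_{u_j}(b)$.

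Take $j$ so large that the fibres of $\psi_{u_j}$ have diameter less than $\rho$. Let $\lambda_j$ be the first time at which some point of $B'$ has a partner at distance at least $\rho$, or $1$ if there is none. Then $\lambda_j>0$.

For $a\in B'$, the path $\lambda\mapsto\psi_{u_j(\lambda)}(a)$, $\lambda<\lambda_j$, starts in $\psi_{u_j}(B')$ and misses $\psi_{u_j}(\partial B)$. By Lemma~\ref{borsuk} it stays in $\psi_{u_j}(B)$. So, using compactness at the endpoint, every $a\in B'$ has a partner within distance $\rho$ at every time $\lambda\leq\lambda_j$.

It follows that $\lambda_j<1$. Indeed, $\psi_{u_j(1)}$ is constant, so at time $1$ two antipodal points of $B'$ would have partners at least $2\rho$ apart in the same fibre of $\psi_{u_j}$. Thus $(u_j(\lambda_j))$ is admissible and close to $(u_j)$, and its limit map $g_0$ is not the identity.

Choose $a_1\in B'\setminus\acl(A'a_0)$ with $g_0(a_1)\neq a_1$. Choose $0<\rho'<|g_0(a_1)-a_1|$ such that no element of the countable set $\acl(A'a_0a_1)$ is at distance $\rho'$ from $a_1$. Let $\lambda'_j\leq\lambda_j$ be the first time at which $a_1$ has a partner at distance at least $\rho'$. For large $j$ this time exists and is positive, so $a_1$ then also has a partner at distance at most $\rho'$. The sequence $(u_j(\lambda'_j))$ is close to $(u_j)$, and its limit map $g$ satisfies $|g(a_1)-a_1|=\rho'$.

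The point $(a_1,g(a_1))$ has rank $2$ over $A'a_0$. By Corollary~\ref{code}(1), $c(g)\notin\acl(A'a_0)$. With Lemma~\ref{upper}, this settles the case $k=1$.

If $k=2$, we also have $g(a_0)=a_0$. Suppose $\rk(c(g)/A')=1$. Then $a_0\notin\acl(A'c(g))$. By Corollary~\ref{code}(2), $c(g)$ is interalgebraic with the canonical base of the diagonal. So $c(g)$ is algebraic, a contradiction.
\end{proof}

\subsection{The configuration}

\begin{Thm}\label{field}
The structure $\M$ interprets a strongly minimal algebraically closed field.
\end{Thm}
\begin{proof}
Start with any admissible $(u_j)$. By Proposition~\ref{lower}, choose $(u'_j)$ close to $(u_j)$, with limit map $g$ such that $\rk(c(g)/A)=k$. Then choose $(u''_j)$ close to $(u'_j)$, with limit map $h$ such that $\rk(c(h)/Ac(g))=k$.

On a small ball $D$ around the centre of $B$, the map $h$ takes values in the interior of $B'$. Taking partners twice, we see that the graph of $gh|_D$ lies in the limit relation of $(u''_j)$ and $(u_j)$. By Lemma~\ref{upper}, $\rk(c(gh)/A)\leq k$.

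Put $c_1=c(g)$, $c_2=c(gh)$ and $c_3=c(h)$. Since $g$ and $h$ are finite-to-one, there is $s_1\in D$ such that none of
\[
s_1,\qquad s_2=h(s_1),\qquad s_3=g(s_2)
\]
lies in $\acl(Ac_1c_2c_3)$. Let $\{i,j,l\}=\{1,2,3\}$. By Corollary~\ref{code}, $s_j$ and $s_l$ are interalgebraic over $c_i$. Moreover $c_i$ is interalgebraic with their canonical base, both over $\acl(Ac_i)$ and over $\acl(Ac_1c_2c_3)$.

The pair $(s_j,s_l)$ also has rank $1$ over $Ac_jc_l$, since both its entries are interalgebraic with $s_i$ there. So that canonical base, and hence $c_i$, is algebraic over $Ac_jc_l$. Consequently any two of $c_1,c_2,c_3$ have rank $2k$ over $A$. As each has rank at most $k$, they all have rank $k$ and are pairwise independent.

Fact~\ref{config} now applies. With $k=1$ it gives a strongly minimal abelian group. We may then repeat this section with $k=2$, and obtain the field.
\end{proof}

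\section{Fields}\label{sec:fields}

In this section we identify the field, and the structure induced on it. Any given definable set belongs to a countable reduct, so we continue to assume that the language is countable.

\subsection{The topology}

The following is an adaptation of Weil's group chunk argument, in the form used by Pillay in \cite{Pi2}.

\begin{Prop}\label{top}
Let $K$ be a strongly minimal field interpretable in a Euclidean structure $\M$. Then $d=2$, and there is an isomorphism $K\cong\C$ under which the induced structure on $K$ is Euclidean.
\end{Prop}
\begin{proof}
A \emph{chart} is an injective map $F\circ c$ from a non-empty open subset of $M$ to $K$, where $F$ is definable and $c$ is a continuous section of a definable set with finite fibres over $M$. Charts exist by Lemma~\ref{germs}. Call a chart \emph{good} for a group topology on $(K,+)$ if it is a homeomorphism onto an open set.

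Let $\alpha,\beta$ be charts. Choose a regular independent pair $(a,b)$ in the product of their domains, with $\alpha(a)$ and $\beta(b)$ generic. As in \eqref{sum}, there is a chart $\gamma$ such that
\[
\alpha(a')+\beta(b')=\gamma(e'),\qquad e'=q(a',b'),
\]
near $(a,b)$. Each of $a',b',e'$ is locally a continuous function of the other two.

Fix one of the three variables at a time. We see that the images under $\alpha,\beta,\gamma$ of the neighbourhood filters of all these points $a',b',e'$ are translates of one filter $\mathcal N$ at $0$. Since $a'$ is continuous in $(b',e')$, subtraction is continuous at $(0,0)$ for $\mathcal N$. So $\mathcal N$ defines a group topology, for which $\alpha$ and $\beta$ are good near $a$ and $b$.

Two group topologies that agree on a common non-empty open set are equal. Hence all good charts define the same topology, and every chart has a good restriction. This topology is locally homeomorphic to $\R^d$, and therefore Hausdorff.

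Let $\alpha$ be a good chart omitting $0$. For $\lambda\neq0$, the map $\lambda\alpha$ is a chart. So multiplication by $\lambda$ is continuous at one point, and hence everywhere. Similarly $1/\alpha$ is a chart, so inversion is continuous at one point, and hence everywhere on $K^*$.

Near a suitable regular pair we have $\alpha(a')\alpha(b')=\gamma(q(a',b'))$, with $\gamma$ a chart and $q$ continuous and open. As $\gamma$ has a good restriction, multiplication is jointly continuous at some pair. Being biadditive and separately continuous, it is continuous everywhere.

Thus $K$ is a locally compact field that is not totally disconnected. By Pontryagin's theorem it is $\R$ or $\C$. Being strongly minimal, it is $\C$, and $d=2$.

Finally, pull back a definable subset of $K^n$ along a product of translates of good charts. The result is the preimage of a definable set under a continuous map, so it is $F_\sigma$. Countably many such products cover $\C^n$.
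\end{proof}

\subsection{Purity}

\begin{Prop}\label{pure}
In a Euclidean expansion of the complex field, every definable set is constructible.
\end{Prop}
\begin{proof}
By Theorem~\ref{closure}, for every definable $Y\subset\C^n$, the set $\overline Y\setminus Y$ is contained in a definable set of rank less than $\rk Y$. By inverting the last coordinate, the same holds for closures in $\C^{n-1}\times\PP^1$.

Let $f:\C\to\C$ be definable. Closing its graph in $\C\times\PP^1$ adds only finitely many points, so $f$ is continuous outside a finite set. Consider
\[
Q(x,x')=\frac{f(x)-f(x')}{x-x'},\qquad x\neq x'.
\]
The graph of $Q$ has rank $2$. So, for all $x_0$ outside a finite set, $Q$ has only finitely many cluster values in $\PP^1$ at $(x_0,x_0)$. The cluster set is connected, because a bidisc minus the diagonal is connected. Hence $Q$ has a limit in $\PP^1$ at $(x_0,x_0)$.

Suppose this limit is $\infty$. Then $|Q|\geq1$ nearby, so $f$ is a local homeomorphism at $x_0$. Its inverse has a finite complex derivative at every nearby point, and derivative $0$ at $f(x_0)$. This is impossible for an injective holomorphic function.

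So $f$ is holomorphic outside a finite set. Its fibres are finite or cofinite, so by Picard's theorem it has no essential singularity, even at infinity. Therefore $f$ agrees with a rational function outside a finite set.

In a definable family of such functions, the degrees and the numbers of exceptional points are bounded, by saturation. So a definable function of $(x,\bar y)$ is described by finitely many definable functions of $\bar y$. These are the normalised coefficients of the rational function, of the polynomial vanishing at the exceptional points, and of the polynomial interpolating the values there. By induction on the number of variables, every definable function is definable in the pure field. Apply this to characteristic functions.
\end{proof}

\subsection{The trichotomy}

\begin{Thm}\label{main}
Let $\M$ be a Euclidean structure on $\R^d$, $d\geq2$, that is not locally modular. Then $d=2$, and $\M$ is in definable finite-to-finite correspondence with an interpretable field $K\cong\C$. Every definable subset of every $K^n$ is constructible.
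\end{Thm}
\begin{proof}
Combine Theorem~\ref{field} with Propositions~\ref{top} and~\ref{pure}. A generic element of $K$ is interalgebraic with an element of $M$, which gives the correspondence.
\end{proof}

\begin{Cor}
The strongly minimal theories of \cite{Hr1} have no Euclidean model with $d\geq2$. Nor has any strongly minimal expansion of an algebraically closed field that defines a non-constructible set, such as the fusions of two fields in \cite{Hr2}.
\end{Cor}
\begin{proof}
The former are not locally modular and interpret no infinite group. For the latter, apply Propositions~\ref{top} and~\ref{pure} to the field itself.
\end{proof}

The theories of \cite{Hr1} are model complete \cite{Ho}. In particular, they have no model on $\R^d$, $d\geq2$, in which the ternary relation is closed.

\section{A variant: Coloured points}\label{sec:col}

We finish with expansions of the complex field of any finite Morley rank. Here the topological hypothesis is needed only for the coloured set, and not for its complement or for other definable sets.

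We use standard facts on fields of finite Morley rank \cite[Chapters 2 and 3]{Po2}. Such a field is almost strongly minimal, so its rank is additive and definable and, in a countable language, its uncountable models are saturated. It has a unique generic type, and finitely many translates of any generic set cover it.

\begin{Thm}\label{coloured}
In an expansion of the complex field of finite Morley rank, every definable $F_\sigma$ subset of $\C$ is finite or cofinite.
\end{Thm}
\begin{proof}
Passing to a reduct, assume the language is countable. Let $r$ be the rank of the field. The generic elements over any countable set are dense, being invariant under translation by $\Q(i)$. We shall use the following obvious fact.

\smallskip
$(\dagger)$ \emph{If $c$ is generic over $\sigma,x,x'$ and $x\neq x'$, then $\sigma+cx-cx'$ is generic.}

\smallskip
\noindent\textbf{Step 1:} the realisations of a non-algebraic stationary type $p$ over a countable set are dense.

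Otherwise, after a M\"obius transformation, they are bounded. Among the sums $\sigma=\sum c_ix_i$, with the $x_i$ independent realisations of $p$ over the $c_i$, take one of maximal rank over the $c_i$, and work over the $c_i$.

Take a further independent $x\models p$, and $c$ generic over $\sigma,x$. By maximality, $x$ is independent from $\sigma+cx$ over $c$. Let $x'$ be a conjugate of $x$ over $(c,\sigma+cx)$ that is independent from $(\sigma,x,c)$. Then $\sigma+cx-cx'$ is a conjugate of $\sigma$, and it is generic by $(\dagger)$. So every generic element is a sum $\sum c_ix_i$ of the above form. The generic elements are then bounded, a contradiction.

\smallskip
Let $D$ be an infinite definable $F_\sigma$ subset of $\C$ of least rank $k$. Let $m$ be maximal such that some set $\Sigma=c_1D+\dots+c_mD$ has rank $mk$. We work over the parameters of $D$ and the $c_i$.

\smallskip
\noindent\textbf{Step 2:} $mk=r$.

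Suppose that $\Sigma$ is not generic. Take independent generic elements $\sigma\in\Sigma$, $x\in D$ and $c\in\C$. The set
\[
\{x'\in D:\sigma+cx-cx'\in\Sigma\}
\]
is definable and $F_\sigma$. By $(\dagger)$ it contains no generic point of $D$ over $\sigma,x,c$. It therefore has rank less than $k$, and so is finite. Thus $x$ is algebraic over $c$ and $\sigma+cx$. It follows that $\Sigma+cD$ has rank $(m+1)k$, contrary to the choice of $m$.

\smallskip
\noindent\textbf{Step 3:} $m=1$.

The map $\pi:D^m\to\C$, $\pi(x)=\sum c_ix_i$, has generic fibres of some finite size $\mu\geq1$. The set of $\mu$-tuples of distinct points of $D^m$ with a common image is $\sigma$-compact, and finitely many translates of its image cover $\C$. By Baire's theorem, the image of some compact set of such $\mu$-tuples contains a non-empty open set $O$. So the preimages of the generic elements of $O$ form a bounded set.

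Take $x\in D^m$ with $\pi(x)$ generic. Its coordinates are independent and non-algebraic. If $m\geq2$, Step 1 allows us to realise the type of $x$ by first choosing $x_2$ arbitrarily large, then $x_3,\dots,x_m$, and finally $x_1$ so that $\pi(x)\in O$. This is a contradiction.

\smallskip
Hence $k=r$, and every infinite definable $F_\sigma$ subset of $\C$ is generic. Finitely many of its translates cover $\C$, so it has non-empty interior. Its complement is then not dense, and is finite by Step 1.
\end{proof}

\begin{Cor}
If $G$ is an infinite proper $F_\sigma$ subgroup of $\C^*$, then $(\C,+,\cdot,G)$ is not of finite Morley rank. In particular, no bad field has a model on the complex numbers whose green subgroup is a countable union of logarithmic spirals.
\end{Cor}

\begin{Cor}
An expansion of the complex field of finite Morley rank, all of whose definable sets are $F_\sigma$, defines only constructible sets.
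\end{Cor}
\begin{proof}
Every countable reduct expanding the field is saturated, and hence strongly minimal by Theorem~\ref{coloured}. Apply Proposition~\ref{pure}.
\end{proof}

\begin{thebibliography}{BHMW}

\bibitem[BHMW]{BHMW} A. Baudisch, M. Hils, A. Mart\'in-Pizarro and F. O. Wagner, \emph{Die b\"ose Farbe}, J. Inst. Math. Jussieu 8 (2009).

\bibitem[Bo]{Bo} E. Bouscaren, \emph{The group configuration -- after E. Hrushovski}, in: The model theory of groups, Notre Dame Math. Lectures 11, 1989.

\bibitem[Ca1]{Ca1} B. Castle, \emph{Zilber's restricted trichotomy in characteristic zero}, J. Amer. Math. Soc. 37 (2024).

\bibitem[Ca2]{Ca2} B. Castle, \emph{The o-minimal Zilber conjecture in higher dimensions}, arXiv:2406.09285.

\bibitem[CHY]{CHY} B. Castle, A. Hasson and J. Ye, \emph{Zilber's trichotomy in Hausdorff geometric structures}, arXiv:2405.02209.

\bibitem[Cay]{Cay} J. D. Caycedo, \emph{Theories of green points}, arXiv:1401.0495.

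\bibitem[CZ]{CZ} J. D. Caycedo and B. Zilber, \emph{Natural models of theories of green points}, arXiv:1401.3326.

\bibitem[De]{De} K. Deimling, \emph{Nonlinear functional analysis}, Springer, 1985.

\bibitem[EHP]{EHP} P. Eleftheriou, A. Hasson and Y. Peterzil, \emph{Strongly minimal groups in o-minimal structures}, J. Eur. Math. Soc. 23 (2021).

\bibitem[HOP]{HOP} A. Hasson, A. Onshuus and Y. Peterzil, \emph{Definable one dimensional structures in o-minimal theories}, Israel J. Math. 179 (2010).

\bibitem[Ho]{Ho} K. Holland, \emph{Model completeness of the new strongly minimal sets}, J. Symbolic Logic 64 (1999).

\bibitem[Hr1]{Hr1} E. Hrushovski, \emph{A new strongly minimal set}, Ann. Pure Appl. Logic 62 (1993).

\bibitem[Hr2]{Hr2} E. Hrushovski, \emph{Strongly minimal expansions of algebraically closed fields}, Israel J. Math. 79 (1992).

\bibitem[HZ]{HZ} E. Hrushovski and B. Zilber, \emph{Zariski geometries}, J. Amer. Math. Soc. 9 (1996).

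\bibitem[Ma]{Ma} D. Marker, \emph{Semialgebraic expansions of $\C$}, Trans. Amer. Math. Soc. 320 (1990).

\bibitem[PS]{PS} Y. Peterzil and S. Starchenko, \emph{Expansions of algebraically closed fields in o-minimal structures}, Selecta Math. 7 (2001).

\bibitem[Pi1]{Pi1} A. Pillay, \emph{Geometric stability theory}, Oxford University Press, 1996.

\bibitem[Pi2]{Pi2} A. Pillay, \emph{On groups and fields definable in o-minimal structures}, J. Pure Appl. Algebra 53 (1988).

\bibitem[Po1]{Po1} B. Poizat, \emph{L'\'egalit\'e au cube}, J. Symbolic Logic 66 (2001).

\bibitem[Po2]{Po2} B. Poizat, \emph{Stable groups}, American Mathematical Society, 2001.

\bibitem[Z1]{Z1} B. Zilber, \emph{Bi-coloured fields on the complex numbers}, J. Symbolic Logic 69 (2004).

\bibitem[Z2]{Z2} B. Zilber, \emph{Analytic and pseudo-analytic structures}, in: Logic Colloquium 2000, Lecture Notes in Logic 19, 2005.

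\end{thebibliography}

\end{document}
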